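\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
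\newcommand{\cR}{\mathcal{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\db}{\bar\partial}

\begin{document}
\keywords{Kodaira problem, uniruled manifolds, complex tori}
\subjclass[2020]{32J27, 32J17, 32G05, 32Q15}
\title[Algebraic approximation]{Algebraic approximation of Kähler manifolds fibered over threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We decide which compact Kähler manifolds with rational quotient of dimension at most three are algebraically approximable. We first prove that a compact Kähler manifold of any dimension which is projective over a Kähler threefold $Y$ is algebraically approximable, unless $Y$ is bimeromorphic to one of countably many explicit torus quotients. For rationally connected fibrations over these bases we then give a necessary and sufficient condition, which can fail from dimension five on. In particular, every uniruled compact Kähler fourfold is algebraically approximable.
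\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The Kodaira problem asks which compact Kähler manifolds are limits of projective ones. We understand this as in \cite{Sch11}:
\begin{defn}\label{def:app}
A compact complex manifold is \emph{algebraically approximable} if it is the central fiber of a proper holomorphic submersion onto a complex manifold $B\ni0$ such that $0$ is a limit of points with projective fiber.
\end{defn}

All compact Kähler surfaces have this property \cite{Kod63,Buc08}, whereas Voisin found counterexamples in every dimension $\ge4$ \cite{Voi04}. Schrack \cite{Sch11} began the study of uniruled threefolds by lifting approximations from a base surface $S$. He treated threefolds bimeromorphic to $\PP_1\times S$, as well as certain $\PP_1$-bundles and conic bundles. After further work \cite{Gra18,CHL19}, Lin settled all threefolds \cite{Lin17} and all manifolds of algebraic dimension $\dim X-1$ \cite{Lin18}. Hacon and Wang have recently treated minimal Kähler varieties of any dimension \cite{HW26}. These results leave the uniruled case open from dimension four on.

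We solve the lifting problem here for bases of dimension three and fibers of any dimension. One class of bases behaves differently from all others:
\begin{defn}
We say that $X$ is \emph{projective over} $Y$ if there is a surjective projective morphism $X'\to Y'$ with $X'$ bimeromorphic to $X$ and $Y'$ bimeromorphic to $Y$. A threefold is \emph{exceptional} if it is bimeromorphic to $T/\langle g\rangle$, where $T$ is a simple non-algebraic torus of dimension three and Picard number three, and $g$ is a group automorphism of order $3$, $4$ or $6$.
\end{defn}
Exceptional threefolds exist and form countably many bimeromorphic classes (Remark~\ref{rem:exist}). Our main result is proved in sections~\ref{sec:simple} to~\ref{sec:final}:
\begin{thm}\label{thm:main}
Let $X$ be a compact Kähler manifold which is projective over a compact Kähler manifold $Y$ with $\dim Y\le3$. If $Y$ is not exceptional, then $X$ is algebraically approximable.
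\end{thm}

A compact Kähler manifold is projective over its \emph{rational quotient}, the base of its maximal rationally connected fibration \cite{CH24}. If the rational quotient of $X$ is an exceptional threefold $T/\langle g\rangle$, we shall see that $X\to T/\langle g\rangle$ is a projective morphism. Pull back to $T$ the direct image of a sufficiently relatively ample line bundle. After an isogeny, this sheaf has a filtration with quotients of rank one. Let $N(X)\subset\NS(T)_\Q$ be spanned by the differences of their first Chern classes. For any choice of the line bundle, we have:
\begin{thm}\label{thm:crit}
Let $X$ be a compact Kähler manifold whose rational quotient $Y$ has dimension at most three. Then $X$ fails to be algebraically approximable if and only if $Y$ is exceptional and $\dim N(X)\ge2$. For every exceptional $Y$, such manifolds $X$ exist in every dimension $\ge5$.
\end{thm}
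So no exceptional threefold can be admitted in Theorem~\ref{thm:main}. In two cases of special interest, however, the obstruction vanishes:
\begin{thm}\label{thm:four}
Every uniruled compact Kähler fourfold is algebraically approximable.
\end{thm}
\begin{thm}\label{thm:prod}
Let $M$ be a projective manifold and $Y$ a compact Kähler manifold with $\dim Y\le3$. Then every compact Kähler manifold bimeromorphic to $M\times Y$ is algebraically approximable.
\end{thm}
The dimension bounds are optimal, since the product of $\PP_1$ with one of Voisin's fourfolds is not approximable. We do not claim that the projective fibers are dense in our families, as is required in \cite{Lin17}. For fibrations over an exceptional base whose fibers are not rationally connected, we prove only that $\dim N\le1$ is sufficient (Proposition~\ref{prop:torus}).

The proof follows the classification of threefolds by Fujiki \cite{Fuj83} and Lin \cite{Lin17}. Over simple tori and K3 surfaces we reduce the structure group as far as possible and find that all obstructions come from its characters. Over torus fibrations we lift vector fields by means of canonical connections.

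Several ingredients come from earlier work. Deforming a torus fibration along its fibers, and finding projective members by a density argument, is the method of \cite{Kod63,Buc08,Cla18,Lin16}. Voisin \cite{Voi02} and Verbitsky \cite{Ver03} applied the Bando--Siu theorem to sheaves on generic tori. Demailly, Eckl and Peternell \cite{DEP05} proposed to rigidify a three-dimensional torus by line bundles and showed that this alone gives no counterexample. Our examples add a finite group to their construction and, as in \cite{Voi04}, rest on a field of endomorphisms which is not a CM field.

\section{Deformations of projective morphisms}
In this section we collect the tools for lifting a deformation of the base. Unless it is called quasi-projective, a \emph{variety} is a normal irreducible compact complex space bimeromorphic to a Kähler manifold. We write $a(Y)$ for the algebraic dimension, and $\Gamma$ always denotes a finite group.

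\subsection{Good varieties}\label{sec:setup}
\begin{defn}
A variety $Y$ is \emph{good} if every compact Kähler manifold which is projective over $Y$ is algebraically approximable.
\end{defn}
The relation ``projective over'' is transitive, holds for generically finite maps and passes to finite quotients. So a variety which is projective over a good one is good. Moishezon varieties are good because Kähler Moishezon manifolds are projective.

We shall use the following theorem \cite[Theorem~2.1]{Ran91}:
\begin{enumerate}
\item[(R)] If $h\colon X\to X'$ is a morphism of compact complex spaces with $h_*\cO_X=\cO_{X'}$ and $R^1h_*\cO_X=0$, then every deformation of $X$ induces a deformation of $h$.
\end{enumerate}

The following notation is kept throughout. Let $\Gamma$ act on a variety $Y$, and let $X$ be a compact Kähler manifold which is projective over $Y/\Gamma$. Base change, Hironaka's Chow lemma and equivariant resolution give a compact $\Gamma$-manifold $\tilde X$, a bimeromorphic morphism $\tilde X/\Gamma\to X$ and an equivariant projective morphism
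\[f\colon\tilde X\to Y.\]
Here $\tilde X$ may be disconnected, but each component dominates $Y$. By (R), an equivariant deformation $\tilde X_t$ of $\tilde X$ induces a deformation of $X$ whose fibers $X_t$ are bimeromorphic to $\tilde X_t/\Gamma$. They are Kähler for small $t$.

We choose a linearized $f$-ample line bundle $L$ such that the algebra $\cR=\cO_Y\oplus\bigoplus_{n>0}f_*L^n$ is generated by $\cE:=\cR_1$. The sheaves $\cR_n$ are torsion-free. Let $\fg$ be the coherent sheaf of derivations of $\cR$ of degree zero. The restriction of a derivation to $\cO_Y$ is its \emph{symbol}. We call a smooth $\Gamma$-invariant form $\mu\in A^{0,1}(Y,\fg)$ \emph{admissible} if it vanishes near the singular points of $Y$ and satisfies $\db\mu=0=[\mu,\mu]$. For small $\mu$, its symbol is the Beltrami differential of a deformation $Y_\mu$ of $Y$.

\begin{lem}\label{lem:adm}
Suppose that a finite-dimensional space of admissible forms contains a sequence $\mu\to0$ for which $Y_\mu/\Gamma$ is good. Then $X$ is algebraically approximable.
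\end{lem}
\begin{proof}
Sections of $\fg$ are vector fields on $L$ and on $\tilde X$ which lift their symbols. So $\mu$ deforms $L$, $\tilde X$ and $f$ equivariantly, and $X_\mu$ is projective over $Y_\mu/\Gamma$. Thus $X$ has arbitrarily small deformations which are approximable. The Kuranishi family of $X$ is complete at all points near the origin, so its projective fibers accumulate at the origin. It remains to pull it back to a resolution of its base.
\end{proof}

It will also suffice to construct liftings formally:
\begin{lem}\label{lem:artin}
Let $(Y_t)$ be an equivariant deformation of a manifold $Y$ over a smooth germ $B$. Suppose that its formal completion lifts to an equivariant formal deformation of $f$ to which some $f$-ample line bundle extends. If $Y_t$ is projective for a sequence $t\to0$, then $X$ is algebraically approximable.
\end{lem}
\begin{proof}
Let $B'$ be the $\Gamma$-fixed part of the Kuranishi space of $\tilde X$. Over $B'\times B$, the pairs consisting of an equivariant map $\tilde X_s\to Y_t$ and a line bundle on $\tilde X_s$ form an analytic germ, by the existence of relative Douady and Picard spaces. Its projection to $B$ has a formal section, hence a convergent one \cite{Art68}. This gives an equivariant family of projective morphisms $\tilde X_t\to Y_t$.
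\end{proof}

Non-algebraicity of the base enters through a standard observation:
\begin{lem}\label{lem:orbit}
Let a connected linear algebraic group act on a quasi-projective variety $H$. Let $(Y_i)$ be an open cover of a variety $Y$ and $\phi_i\colon Y_i\dashrightarrow H$ meromorphic maps such that the orbit of $\phi_i(y)$ is independent of $i$ for general $y$. Then this orbit is generically constant on the general fiber of the algebraic reduction of $Y$.
\end{lem}
\begin{proof}
We replace $H$ by the smallest closed invariant subset containing the images, which is irreducible. By \cite{Ros56}, finitely many invariant rational functions separate the orbits in a dense open subset of $H$. They pull back to meromorphic functions on $Y$.
\end{proof}

\subsection{Tori and torus bundles}
A vector bundle on a torus $F$ is \emph{homogeneous} if it is isomorphic to all its translates. By \cite{Mat59,Mor59}, this holds if and only if it is an iterated extension of elements of $\Pic^0(F)$, and if and only if it is flat. As $\pi_1(F)$ is abelian, such a bundle has the form $(V,\db+A)$, where $(V,\nabla^V)$ is unitary flat and $A$ is a parallel $(0,1)$-form whose coefficients are commuting nilpotent endomorphisms.

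More generally, we say that a bundle has \emph{slope} $\theta\in\NS(F)_\Q$ if, after pull-back by an isogeny, it is the tensor product of a homogeneous bundle and a line bundle of class $\theta$. We identify classes on a torus with constant forms.
\begin{lem}\label{lem:conn}
A bundle of slope $\theta$ has a canonical connection, compatible with the holomorphic structure, with curvature $-2\pi i\theta\cdot\mathrm{id}$. These connections are compatible with translations, tensor products and all holomorphic maps between bundles of the same slope.
\end{lem}
\begin{proof}
For $\theta=0$ take $\nabla^V+A$. On a Fourier mode of frequency $\xi\ne0$, the operator $\db+A$ acts as $i\xi^{0,1}+A$, which is injective. So holomorphic sections are parallel. Applying this to $\mathcal{H}om$-bundles gives both independence of the presentation and the compatibilities. In general we tensor with a unitary connection of constant curvature on the line bundle. The result does not depend on the choice of the line bundle, so it descends along the isogeny.
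\end{proof}

Let $\Gamma$ act on a torus $T$, and let $F\subset T$ be a subtorus preserved by the linear parts. For an equivariant holomorphic map from a variety $S$ to $T/F$, we call $Y=S\times_{T/F}T$ a \emph{standard $F$-bundle} over $S$. An invariant constant form $\beta\in H^{0,1}(T/F)\otimes\Lie F$ deforms $T$ to a torus $T_\beta$ and $Y$ to a standard $F$-bundle $Y_\beta$. Any invariant form on $S$ in the Dolbeault class of $\beta$ gives an equivariantly isomorphic bundle.
\begin{lem}\label{lem:std}
\begin{enumerate}[(i)]
\item There are arbitrarily small $\beta$ such that $Y_\beta$ has a finite equivariant map onto $S\times F'$, where $F'$ is isogenous to $F$ and $\Gamma$ acts diagonally.
\item Let $Y\to S$ be an equivariant fibration of smooth varieties whose smooth fibers are tori, with trivial monodromy. Then $Y$ has a generically finite equivariant map onto a standard bundle over $S$ with $T=\Alb(Y)$.
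\end{enumerate}
\end{lem}
\begin{proof}
(i) We approximate an equivariant $\C$-linear projection $\Lie T\to\Lie F$ by an equivariant projection $\pi$ which is rational with respect to the lattices. Let $\beta$ be the antilinear part of $\pi$. Then $\pi$ induces a holomorphic map $T_\beta\to F'$ which is finite on $F$.

(ii) The global invariant cycle theorem (\cite[4.1.1]{Del71}, whose proof applies to compact Kähler manifolds) shows that $H^1(Y,\Q)$ surjects onto $H^1$ of a smooth fiber. So the smooth fibers map finitely onto translates of a subtorus $F\subset\Alb(Y)$, and $Y\to T/F$ factors through $S$.
\end{proof}

\section{K3 surfaces and simple tori}\label{sec:simple}
In this section $Y$ is a K3 surface or two-dimensional torus with $a(Y)=0$, or a simple non-algebraic torus of dimension three. The proper subvarieties of positive dimension of $Y$ consist of finitely many curves (none for tori), which can be contracted to points of a variety $W$. We call $U\subset Y$ \emph{large} if it is the complement of these curves and of finitely many points.

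\subsection{The minimal structure group}
Over a large open set $U$, the sheaf $\cE$ is locally free of some rank $r$, and $\tilde X\subset\PP(\cE)$ is flat. Among the holomorphic reductions of the frame bundle of $\PP(\cE)$ to algebraic subgroups $G\subset\mathrm{PGL}_r$, defined over large open sets, we choose a reduction $P$ with $G$ minimal.
\begin{lem}\label{lem:fixed}
Let $H$ be a quasi-projective $G$-variety with a linearized ample line bundle. Every section of $P\times^GH$ over a large open set is given by a $G$-fixed point of $H$.
\end{lem}
\begin{proof}
In local meromorphic frames of $\cE$ on $W$, the section is given by maps to $\mathrm{PGL}_r\times^GH$. They are meromorphic by Levi's extension theorem. By Lemma~\ref{lem:orbit}, their values lie in a single orbit outside a proper analytic subset of $W$, which is finite. So the section reduces $P$ to the stabilizer of a point of $H$. By minimality, this stabilizer is $G$.
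\end{proof}
We write $V_P$ for the bundle associated with a representation $V$ of $G$. It extends to a coherent sheaf on $W$, by Levi's theorem and because $V$ is a subquotient of a sum of tensor powers of $\End(\C^r)$. The lemma has three consequences:
\begin{enumerate}[(a)]
\item Sections and subbundles of $V_P$ come from invariant vectors and subspaces of $V$.
\item Taking for $H$ a Hilbert scheme, we get $\tilde X|_U=P\times^G\tilde X_y$. The $f$-ample bundle $L':=L^r\otimes f^*(\det\cE)^{-1}$ comes from a $G$-linearized bundle on $\tilde X_y$.
\item Taking $H=\mathrm{PGL}_r/G$, we see that all reductions to $G$ are right translates of $P$. They have the same Atiyah algebra $\At(P)$, on which $\Gamma$ therefore acts (we take $U$ to be $\Gamma$-stable).
\end{enumerate}
By (b), a formal deformation of $(U,P)$ with compact support induces a formal deformation of $f$ and $L'$.

\subsection{Surfaces}
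\begin{prop}\label{prop:k3}
A K3 surface or two-dimensional torus $Y$ with $a(Y)=0$ is good.
\end{prop}
\begin{proof}
Here $\Gamma=1$. Let $\sigma\ne0$ be a holomorphic $2$-form. As $\NS(Y)$ is negative definite, there is a real $(1,1)$-class $\rho\perp\NS(Y)$ with $\rho^2>0$. The classes $\rho$ and $\bar\sigma$ vanish on all curves, so they have closed representatives with compact support in $U$. For every $V$, the space $H^2_c(U,V_P)$ is the second cohomology of a coherent sheaf on $W$. It is thus finite-dimensional, and Serre duality gives
\begin{equation}\label{eq:serre}
H^2_c(U,K_U\otimes V_P)^*=H^0(U,V_P^*)=(V^*)^G.
\end{equation}
In particular, a compactly supported $4$-form with integral zero equals $\sigma\wedge db$ for some compactly supported $(0,1)$-form $b$.

We can therefore solve, order by order,
\[\sigma_t\wedge\sigma_t=0,\qquad \sigma_t=\sigma+\sum_{n\ge1}t^n\rho_n,\]
with closed compactly supported forms $\rho_n$ such that $[\rho_1]=\rho$ and $[\rho_n]\in\C\bar\sigma$ for $n\ge2$. The kernel of $\sigma_t$ defines a formal deformation of $Y$. Its period has square zero, so it equals $\sigma+t\rho+ct^2\bar\sigma$ for a constant $c$. By the local Torelli theorem, this is the completion of a convergent family $(Y_t)$. A rational class close to $\rho$ has positive square and is orthogonal to the period for some small $t$. So $Y_t$ is projective for a sequence $t\to0$.

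Let $A$ be a connection on $P$ compatible with the holomorphic structure, with curvature $\Theta(A)$. Then $\sigma\wedge\Theta(A)=0$. By Lemma~\ref{lem:artin}, it suffices to find $A_t=A+\sum t^na_n$, with $a_n\in A^{0,1}_c(U,\ad P)$, such that $\sigma_t\wedge\Theta(A_t)=0$.

Let $A'$ be a solution modulo $t^n$, and let $\eta$ be the coefficient of $t^n$ in $\sigma_t\wedge\Theta(A')$. It has compact support, and we must solve $\sigma\wedge\db a_n=-\eta$. By \eqref{eq:serre} this is possible if $\int\chi(\eta)=0$ for every $G$-invariant linear form $\chi$ on $\Lie G$. Since $\chi(\Theta(A'))=\chi(\Theta(A))+d\chi(A'-A)$, Stokes' theorem gives
\[\int_U\sigma_t\wedge\chi(\Theta(A'))=\int_U(\sigma_t-\sigma)\wedge\chi(\Theta(A)).\]
By Chern--Weil theory, the class of $\chi(\Theta(A))$ in $H^2(U,\C)$ is a linear combination of first Chern classes of line bundles associated with characters of $G$. It thus comes from $\NS(Y)_\C$, and the last integral vanishes.
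\end{proof}

\subsection{Three-dimensional tori}
Now let $Y=T$ be simple and non-algebraic of dimension three. The \emph{index} of a non-degenerate class in $\NS(T)_\Q$ is the number of negative eigenvalues of its Hermitian form.
\begin{lem}\label{lem:arith}
\begin{enumerate}[(i)]
\item $\End(T)_\Q$ is a field of degree dividing $6$. The linear parts of $\Gamma$ generate $\Q$ or an imaginary quadratic field $K$.
\item Every class $\theta\ne0$ in $\NS(T)_\Q$ is $\Gamma$-invariant and non-degenerate of index $1$ or $2$. We have $\NS(T)_\Q=\theta\cdot k$ for a subfield $k$ of degree $1$ or $3$, and $\theta$ is the trace of an alternating $k$-bilinear form on $H_1(T,\Q)$.
\item A sum of two classes of index $1$ has index $1$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The division algebra $\End(T)_\Q$ acts on $\Q^6$, so its dimension divides $6$ and it is commutative. If it were cyclotomic of degree $6$, then $T$ would be an abelian variety of CM type.

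(ii) The kernel of $\theta$ is a subtorus, hence zero, and $\theta$ is indefinite. Let $k$ be the fixed field of the adjoint involution of $\theta$. Then $\NS(T)_\Q=\theta\cdot k$, and $\theta$ is the trace of a non-degenerate alternating form over $k$. So $6/[k:\Q]$ is even. The involution is therefore complex conjugation on $K$, and the roots of unity preserve $\theta$.

(iii) Index $1$ means negative determinant. Suppose that $a,b$ have index $1$ and $a+b$ does not. Since $-a$ has index $2$, we have $a+b\ne0$. The cubic $\det(a+sb)$ is then negative at $0$, positive at $1$ and negative for $s\gg0$, so it has three distinct real roots. Hence $\phi=b^{-1}a$ has three $b$-orthogonal eigenlines. The rational classes $b$, $b\phi$, $b\phi^2$ span over $\R$ all Hermitian forms which are diagonal for these lines. This makes $T$ algebraic, a contradiction.
\end{proof}

We may pull everything back by multiplication by an integer on $T$, replacing $\Gamma$ by the group of all lifts. We do this so that $\dim G$ is as small as possible. As $\pi_1(U)=\pi_1(T)$, we may also trivialize the covering $P/G^0$. So from now on $G$ is connected. For a character $\chi$ of $G$, let $L_\chi$ be the associated line bundle, extended to $T$. We define
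\[N:=\sum_\chi\Q\,c_1(L_\chi)\subset\NS(T)_\Q.\]

Recall the theorem of Bando and Siu \cite{BS94}: the discriminant $\Delta=2rc_2-(r-1)c_1^2$ of a stable reflexive sheaf of rank $r$ on a compact Kähler $n$-fold satisfies $\Delta\cdot\omega^{n-2}\ge0$, and equality forces the sheaf to be a projectively flat Hermitian vector bundle.
\begin{lem}\label{lem:solv}
The group $G$ is solvable. It has a commutative quotient $G'$ such that $H^2_c(U,\ad P)\to H^2(T,\cO_T)\otimes\Lie G'$ is injective.
\end{lem}
\begin{proof}
Let $V$ be an irreducible representation of $G$. By (a), the reflexive extension of $V_P$ has no subsheaves of intermediate rank, so it is stable for every Kähler class. Its discriminant thus defines a semidefinite rational $(1,1)$-class on the dual torus. That torus is simple and non-algebraic, so the discriminant is zero. Hence $\End(V)_P$ is unitary flat, and so is a sum of line bundles. By (a), the commutator subgroup of $G$ acts trivially on $\End(V)$, hence by scalars on $V$. The Lie--Kolchin theorem gives $\dim V=1$. So $G$ is solvable.

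For a vector bundle on $T$, the groups $H^1(U,\cdot)$ and $H^2_c(U,\cdot)$ agree with $H^1(T,\cdot)$ and $H^2(T,\cdot)$. A non-degenerate line bundle has cohomology only in the degree given by its index, and a non-trivial element of $\Pic^0(T)$ has none \cite[Chapter~3]{BL04}.

Let $\fu$ be the Lie algebra of the unipotent radical, and $\chi$ a weight of a maximal torus of $G$ on $\fu/[\fu,\fu]$. Then $G$ acts on the affine line with linear part $\chi$ and without fixed point. By Lemma~\ref{lem:fixed}, the associated $L_\chi$-torsor is non-trivial, so $H^1(T,L_\chi)\ne0$. Thus either $L_\chi$ has index $1$, or $L_\chi$ is trivial and then $\chi=1$ by (a). By Lemma~\ref{lem:arith}(iii), the same alternative holds for all weights of $\fu$, and the weight spaces of index $1$ form an ideal $\fu_+$. We have $H^2_c(U,(\fu_+)_P)=0$, which gives the injectivity for $G':=G/\exp\fu_+$.

The group $G'$ is the product of an algebraic torus and a unipotent group $G_0$. If $V$ is a faithful representation of $G_0$, then $V_P$ is an iterated extension of trivial bundles and so extends to a homogeneous bundle on $T$. This bundle is flat, with monodromy in a commutative algebraic subgroup $H\subset\mathrm{GL}(V)$. Lemma~\ref{lem:fixed} for $\mathrm{GL}(V)/H$ shows that $G_0$ is conjugate to a subgroup of $H$.
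\end{proof}
\begin{rem}\label{rem:N}
This proof applies to any torsion-free sheaf $\cE$ on $T$. Since $G$ fixes a complete flag, $\cE$ acquires a filtration with quotients of rank one after an isogeny, and the differences of their first Chern classes span $N$. Any such filtration can be used, by the Jordan--Hölder theorem for sheaves modulo those with finite support. One can also use any $\cR_m$ with $m>0$, because $G$ acts with finite kernel on its projectivized fiber.
\end{rem}

\begin{prop}\label{prop:torus}
If $\dim N\le1$, or if all linear parts of $\Gamma$ are $\pm1$, then $X$ is algebraically approximable.
\end{prop}
\begin{proof}
The invariant constant Beltrami differentials $\nu$ with $\nu\lrcorner\theta=0$ for all $\theta\in N$ form a vector space. Its germ $B$ at $0$ parametrizes the complex structures on $V=H_1(T,\R)$ near the given structure $J$ for which $\Gamma$ is holomorphic and $N$ has type $(1,1)$. We claim that $J$ is a limit of points of $B$ whose tori are isogenous to products of elliptic curves. There are three cases.
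\begin{enumerate}[(i)]
\item The linear parts are $\pm1$ and $N=\Q\theta$, where possibly $\theta=0$. Decompose $V$ into three $\theta$-orthogonal complex lines. A linear automorphism of $(V,\theta)$ close to the identity makes them rational, and we conjugate $J$ by it.
\item The linear parts generate $K$ and $N=\Q\theta$. Then $V=V_+\oplus V_-$, orthogonally for $\theta$, where $J$ acts on $V_\pm$ as $\pm i\in K\otimes\R$. We approximate this by an orthogonal decomposition into $K$-rational subspaces.
\item The linear parts are $\pm1$ and $\dim N\ge2$ (compare \cite{DEP05}). Then $k$ is cubic, $H_1(T,\Q)=k^2$, and $J=\left(\begin{smallmatrix}a&b\\c&-a\end{smallmatrix}\right)$ with entries in $k\otimes\R$ and $a^2+bc=-1$. The $k$-points of this quadric are dense, as one sees by solving for $c$. They give tori isogenous to $(\C/\mathbb{Z}[i])^3$.
\end{enumerate}

It remains to lift the family over $B$ formally. The inclusion of differential graded Lie algebras $A^{0,\bullet}_c(U,T_U)^\Gamma\subset A^{0,\bullet}(T,T_T)^\Gamma$ is surjective on $H^1$ and injective on $H^2$. So the completed family is given by an invariant formal Beltrami differential with compactly supported coefficients. We lift it to $A^{0,1}_c(U,\At(P))$ order by order.

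Each obstruction lies in $H^2_c(U,\ad P)$. By Lemma~\ref{lem:solv}, it vanishes if the induced deformation of the $G'$-bundle extends to the next order. This bundle extends to $T$, where it consists of line bundles with classes in $N$ and of elements of $H^1(\cO_T)$. Their deformations always extend, because the relevant components of the relative Picard space are smooth over $B$ and $h^1(\cO)$ is constant. So the obstruction vanishes, and averaging makes the lift invariant. We conclude by Lemma~\ref{lem:artin}.
\end{proof}

\section{Torus fibrations over curves}
Let $q\colon Y\to C$ be an equivariant fibration of a compact Kähler manifold over a curve, whose smooth fibers are tori of dimension one or two. We denote by $\fg_v\subset\fg$ the subsheaf of derivations with vertical symbol. By Serre duality, every class in $H^1$ of a vector bundle on $C$ has a Dolbeault representative supported in any given non-empty open set. It is therefore enough to lift vector fields over a small part of $C$:
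\begin{lem}\label{lem:lift}
Suppose that all $\cR_n$ are homogeneous on the very general fiber. Then there is a non-empty $\Gamma$-stable open set $U\subset C$ such that every invariant $\nu\in A^{0,1}_c(U,q_*T_{Y/C})$ is the symbol of an admissible form depending linearly on $\nu$.
\end{lem}
\begin{proof}
On a very general fiber $Y_c$, Lemma~\ref{lem:conn} lifts each constant vector field to a holomorphic derivation of $\cR|_{Y_c}$. By generic base change, $q_*\fg_v\to q_*T_{Y/C}$ is generically surjective. So it splits equivariantly over a suitable $U$. The resulting forms are multiples of $d\bar c$ and holomorphic along the fibers, hence admissible.
\end{proof}

\begin{prop}\label{prop:ab}
If some smooth fiber of $q$ is algebraic and $a(Y)=1$, then $Y/\Gamma$ is good.
\end{prop}
\begin{proof}
Let $Y_c$ be algebraic. The image of $H^2(Y,\Q)^\Gamma$ in $H^2(Y_c,\Q)$ is a sub-Hodge structure whose real span contains a Kähler class. It also contains the Néron--Severi component of this class, which is Kähler by the Hodge index theorem. So there is an invariant integral class $\alpha$ which is ample on $Y_c$. The kernel $I$ of $H^2(Y,\Q)^\Gamma\to H^2(Y_c,\Q)$ is a sub-Hodge structure independent of $c$, so $\alpha$ is of type $(1,1)$, and then ample, on all smooth fibers. By \cite{Tak95} and duality, the sheaves $R^iq_*\cO_Y$ are locally free. Hence $\alpha$ has image zero in $R^2q_*\cO_Y$, and over each small disc in $C$ it is the class of a line bundle $H$.

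We claim that every coherent sheaf $\cF$ on $Y$ is homogeneous on the general fiber. For $y$ in a smooth fiber $Y_c$, let $\iota_y(z)=2y-z$. The ample bundle $H_y=H\otimes\iota_y^*H$ on $Y_c$ depends only on $\alpha$ and $y$. For $m\gg0$, bases of $H^0(H_y^m)$ and $H^0(\cF\otimes H_y^m)$ turn the triple $(Y_c,y,\cF|_{Y_c})$ into a point of the product of a Hilbert scheme, a projective space and a Quot scheme. This point is well defined up to a product of two general linear groups.

Near each point of $C$, the bundle $H$ makes $Y$ bimeromorphic to a projective family. So all these data are algebraic over the field of meromorphic germs on $C$, and the bases can locally be chosen meromorphically in $y$. By Lemma~\ref{lem:orbit}, two general points of a general fiber are related by an automorphism preserving $\alpha$ and the isomorphism class of $\cF|_{Y_c}$. The translations have finite index among the automorphisms preserving $\alpha$, so the claim follows.

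We may now apply Lemma~\ref{lem:lift}, with $U$ small. The forms $\nu$ do not change the fibers outside $U$, so $M=I\oplus\Q\alpha$ is a sub-Hodge structure on every $Y_\nu$. On $Y$ we have $M^{0,2}=H^1(C,R^1q_*\cO_Y)^\Gamma$. Contraction with $\alpha^{1,1}$ is an isomorphism $q_*T_{Y/C}\to R^1q_*\cO_Y$ over $U$. Hence $\nu\mapsto\nu\lrcorner\alpha^{1,1}$ maps some finite-dimensional space of forms $\nu$ onto $M^{0,2}$.

Up to sign, this map is the derivative of the $(0,2)$-component of $\alpha^{1,1}$ on $Y_\nu$. By the implicit function theorem, every class in $M_\R$ close to $\alpha^{1,1}$ has type $(1,1)$ on some $Y_\nu$ with $\nu$ small. Since $\alpha^{1,1}\in\alpha+I_\R$, we can take this class in $\alpha+I$. It is then rational and ample on a smooth fiber, so $Y_\nu$ is Moishezon. Lemma~\ref{lem:adm} finishes the proof.
\end{proof}
Together with Proposition~\ref{prop:k3} and the classification of surfaces, this yields:
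\begin{cor}\label{cor:surf}
Varieties of dimension at most two are good.
\end{cor}

Next we consider fibers without meromorphic functions:
\begin{prop}\label{prop:a0}
Let $Y\to C$ be a standard $F$-bundle with $\dim F=2$ and $a(F)=0$. Then $Y/\Gamma$ is good.
\end{prop}
\begin{proof}
Suppose first that $\ch_2(\cR_n)\cdot[Y_c]\ne0$ for some $n$. The pairing $\int\ch_2(\cR_n)\wedge a\wedge b$ on $H^1(Y,\Q)$ is invariant, respects the Hodge structure and is non-degenerate on $q^*H^1(C,\Q)$. The orthogonal complement is thus a $\Gamma$-stable sub-Hodge structure which maps isomorphically onto $H^1(F,\Q)$. It gives a finite equivariant map $Y\to C\times F'$ with $F'$ a two-dimensional torus. So $Y/\Gamma$ is projective over a surface, and Corollary~\ref{cor:surf} applies.

Otherwise, filter $\cR_n|_{Y_c}$, for general $c$, so that the quotients $\cG_i$ are torsion-free without subsheaves of intermediate rank. They are stable and $\NS(F)$ is negative definite, so
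\[\ch_2(\cG_i)\le c_1(\cG_i)^2/(2\operatorname{rk}\cG_i)\le0.\]
The left-hand sides add up to zero. Hence each $\cG_i$ is a unitary flat bundle, and $\cR_n|_{Y_c}$ is homogeneous. By Lemma~\ref{lem:lift}, the deformations $Y_\beta$ of Lemma~\ref{lem:std}(i) come from a finite-dimensional space of admissible forms. They are projective over the surfaces $F'$, and we conclude by Lemma~\ref{lem:adm}.
\end{proof}

\section{Elliptic bundles over surfaces}
\subsection{The spectrum of a sheaf}\label{sec:spec}
Let $E$ be an elliptic curve with linear coordinate $z$, and $p\colon Y\to S$ a standard $E$-bundle with $\dim S\le2$. In this subsection we assume:
\begin{enumerate}
\item[$(*)$] Every irreducible subvariety of $Y$ of positive dimension is a union of fibers of $p$.
\end{enumerate}
A line bundle $Q$ of degree $n\ne0$ on the fibers defines a multisection, formed by the points $y$ with $\cO(ny)\cong Q|_{Y_{p(y)}}$. So by $(*)$ all line bundles have degree zero on the fibers. This remains true after a generically finite base change onto any subvariety of $S$ of positive dimension.
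\begin{lem}\label{lem:ss}
A torsion-free sheaf $\cF$ on $Y$ is locally free and homogeneous along all but finitely many fibers.
\end{lem}
\begin{proof}
The singular set of $\cF$ has dimension at most one, so it lies in finitely many fibers. By Noetherian induction, it suffices to prove semistability over the general point $s$ of each irreducible subvariety of positive dimension. We pass to a resolution of this subvariety and put $\cG=\mathcal{E}nd(\cF)^{\otimes m}$ with $m>(\operatorname{rk}\cF)^2$.

Suppose that $\cF|_{Y_s}$ is unstable. By Atiyah's classification \cite{Ati57}, $\cG|_{Y_s}$ then has a semistable direct summand with $\deg/\operatorname{rk}>1$, and such a summand is globally generated. So the image of $p^*p_*\cG\to\cG$ has positive degree on the general fiber, a contradiction.
\end{proof}

Now let $\dim S=2$. Let $Z\subset S$ be a finite $\Gamma$-stable set containing the singular points of $S$ and the exceptions of Lemma~\ref{lem:ss} for $\cE$. The Jordan--Hölder factors of the bundles $\cE|_{Y_s}$ sweep out a divisor in $(S\setminus Z)\times\Pic^0(E)$, whose closure is analytic by the Remmert--Stein theorem. On a smooth generically finite cover $S'$ of $S$, they are therefore given by holomorphic maps $x\colon S'\to\Pic^0(E)$. We call these maps the \emph{spectrum} of $\cE$. The spectrum of $\cR_n$ consists of sums of them.

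Let $\cF$ be the pull-back of $\cR_n$ to $Y'=S'\times_SY$, and $x$ a member of its spectrum. Locally over $S'$, choose a line bundle $\mathcal{P}$ inducing $x$. The image of
\[p^*p_*(\cF\otimes\mathcal{P}^{-1})\otimes\mathcal{P}\to\cF\]
is a global coherent subsheaf whose restriction to the general fiber is a non-zero sum of copies of $x(s)$. We call such a sheaf \emph{isotypic of type $x$}. Repeating this with the quotient, we get a subsheaf $\cR_{n,x}$, filtered by isotypic sheaves, which restricts to the $x(s)$-primary summand on the general fiber.

For $s\notin Z$, let $v$ be the covariant derivative along $\partial/\partial z$ for the canonical connection on $\cE|_{Y_s}$. On very general fibers it extends to a derivation of $\cR$. To see how it depends on $s$, fix $b\notin Z$ and write $\cE|_{Y_b}=(V,\db+A(b)d\bar z)$ with $A(b)$ nilpotent. By Fourier expansion, varying the parallel endomorphism $A(b)$ gives a family with surjective Kodaira--Spencer map, hence a complete family. So near $b$ we have $\cE=(V,\db+A(s)d\bar z)$ with $A(s)$ holomorphic in $s$, and
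\[v_b:=\nabla^V_{\partial/\partial z}\]
is a holomorphic operator on $\cE$.

We use the coordinate $a\mapsto\db+a\,d\bar z$ on $\Pic^0(E)$. The eigenvalues of $A(s)$ are then the differences $x(s)-x(b)$ for the local branches $x$ of the spectrum. The unitary connection belonging to $\db+a\,d\bar z$ is $d+a\,d\bar z-\bar a\,dz$. Therefore
\begin{equation}\label{eq:v}
v=v_b-\overline{(x(s)-x(b))}\qquad\text{on the $x(s)$-primary summand.}
\end{equation}

\begin{prop}\label{prop:const}
If the spectrum of $\cE$ is constant, then $X$ is algebraically approximable. This is always the case if $a(S)\ne1$.
\end{prop}
\begin{proof}
If the spectrum is constant, $v$ is holomorphic by \eqref{eq:v}. As the $\cR_n$ are torsion-free, it is a section of $\fg$ over $S\setminus Z$. It transforms under $\Gamma$ like $\partial/\partial z$. We represent the forms of Lemma~\ref{lem:std}(i), linearly, by invariant forms $\beta\otimes\partial/\partial z$ on $S$ which vanish near $Z$. The forms $\beta\otimes v$ are admissible. For arbitrarily small $\beta$, the bundle $Y_\beta$ is projective over $S$. So Corollary~\ref{cor:surf} and Lemma~\ref{lem:adm} apply.

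If $a(S)=0$, all maps $S'\to\Pic^0(E)$ are constant. Let $a(S)=2$, take $S'$ projective, and suppose that $x$ is not constant. The determinant $Q$ of an isotypic sheaf restricts to $mx$ on the fibers of $Y'$, with $m>0$. Consider the morphism of Hodge structures
\[H^2(Y',\Q)\to\Q(-1)\oplus H^2(S',\Q),\qquad\alpha\mapsto\bigl(p_*\alpha,\ p_*(\alpha\cdot c_1(Q))\bigr).\]
Its image is polarizable and surjects onto $\Q(-1)$. So some $\alpha$ with $p_*\alpha=1$ maps to a Hodge class. Then $p_*(\alpha^{2,0}\cdot c_1(Q))=0$.

Extend $dz$ to a holomorphic $1$-form on $Y'$ and write $\alpha^{2,0}=p^*\sigma+p^*\eta\wedge dz$. An $E$-invariant curvature form of $Q$ has no term in $dz\wedge d\bar z$, and the coefficient of $d\bar z$ in it is a non-zero constant times $dx$. Hence $\eta\wedge dx=0$. So $\alpha^{2,0}$ vanishes over a general fiber of $x$. Over this curve, a multiple of $\alpha$ is the class of a line bundle of non-zero degree on the fibers, contrary to $(*)$.
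\end{proof}

\subsection{Algebraic dimension two}
\begin{prop}\label{prop:a2}
Every three-dimensional variety of algebraic dimension two is good.
\end{prop}
\begin{proof}
The algebraic reduction is an elliptic fibration \cite[Theorem~12.4]{Uen75}. So the variety is bimeromorphic to $Y/\Gamma$, where $Y\to B$ is an equivariant elliptic fibration of a compact Kähler manifold over a smooth projective surface, with monodromy trivial modulo $3$. A finite monodromy group with this property is trivial.

Suppose first that the $j$-invariant is not constant. After blowing up, let $B\to C$ be its Stein factorization. Locally over $B$, a holomorphic $2$-form on $Y$ equals $\eta\wedge dz$ modulo forms from $B$, where $dz$ has periods $1$ and $\tau$. Integration over the two cycles shows that $\eta$ and $\tau\eta$ are closed, so $d\tau\wedge\eta=0$. All holomorphic $2$-forms therefore vanish on the general fiber $Y_c$ of $Y\to C$. Hence an invariant rational class close to an invariant Kähler class polarizes $Y_c$, and with it $\Alb(Y_c)$.

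The fibration $Y_c\to B_c$ has trivial monodromy, so its fibers map onto translates of an elliptic curve in $\Alb(Y_c)$. Let $A_c$ be the complementary abelian subvariety for the polarization. Over a Zariski open subset of $C$, the Stein factorizations of the maps $Y_c\to\Alb(Y_c)/A_c$ form a proper equivariant fibration in curves. The components of the cycle space of $Y$ are compact \cite{Fuj78}, so it extends to an equivariant meromorphic map $Y\dashrightarrow S$ onto a surface. The map $Y\dashrightarrow B\times S$ is generically finite onto its image. So $Y/\Gamma$ is projective over $S/\Gamma$, and is good.

Now let $j$ be constant. By Lemma~\ref{lem:std}(ii), we may assume that $Y$ is a standard $E$-bundle over $B$, and that $T/E$ is a quotient of $\Alb(B)$, hence algebraic. Let $A\supset E$ be the largest abelian subvariety of $T$, and $A'$ a $\Gamma$-stable complement of $E$ in $A$. The map $T\to T/A'\times T/E$ is finite. So $T\to T/A'$ is projective, and $Y$ is projective over its image $Y_1$ in $T/A'$.

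A curve in $T/A'$ generates an abelian subvariety. Its preimage in $T$ is algebraic and so lies in $A$. Thus all curves in $T/A'$ are translates of $A/A'$. If $\dim Y_1\le2$, we are done by Corollary~\ref{cor:surf}. Otherwise the normalization of $Y_1$ is a standard elliptic bundle over a projective surface whose only curves are the fibers. It satisfies $(*)$, and Proposition~\ref{prop:const} applies.
\end{proof}

\subsection{Non-constant spectrum}
In the remaining case $v$ need not be holomorphic. We compensate for this by moving the base $S$ at the same time:
\begin{prop}\label{prop:a1}
Let $q\colon Y\to C$ be a standard $F$-bundle over a curve with $\dim F=2$ and $a(F)=1$. Then $Y/\Gamma$ is good.
\end{prop}
\begin{proof}
By Proposition~\ref{prop:a2}, we may assume $a(Y)=1$. Let $E\subset F$ be the unique elliptic curve, and $u$ a linear coordinate on $F/E$. The elliptic surface $S=Y/E$ is not algebraic, so its curves are fibers over $C$. Hence both $S\to C$ and $p\colon Y\to S$ satisfy $(*)$, and we use the notation of section~\ref{sec:spec}. The spectrum of $\cE$ is constant along the fibers of $S\to C$. After a Galois base change, enlarging $\Gamma$, it consists of maps $x\colon C\to\Pic^0(E)$. By Proposition~\ref{prop:const}, we may assume that they are not all constant.

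\emph{Step 1: a grading of $\cR$.} Let $\theta\in\NS(F)$ be the pull-back of the class of a point of $F/E$. A line bundle $Q$ on $Y$ has a spectrum $x_Q\colon C\to\Pic^0(E)$. Its restriction to $Y_c$ comes from $S_c$ up to an element of $\Pic^0(F)$, so it has class $\delta(Q)\theta$ for an integer $\delta(Q)$. If $\delta(Q)=0$, then $Q$ defines a map $C\to\Pic^0(F)$. All curves in $\Pic^0(F)$ are translates of $\Pic^0(F/E)$, so $x_Q$ is constant. It follows that there is a holomorphic $1$-form $\varphi$ on $C$ with $dx_Q=\delta(Q)\varphi$ for all $Q$.

Applying this to determinants of isotypic sheaves, we find $\varphi\ne0$ and
\[dx=\delta(x)\varphi,\qquad\delta(x)\in\Q,\]
for each $x$ in the spectrum of some $\cR_n$. Let $D$ act on $\cR_{n,x}$ by $\delta(x)$. Since $\delta$ is additive, $D$ is a meromorphic section of $\fg$ with symbol zero. All divisors on $Y$ consist of fibers of $q$, so its poles are bounded by $q^*R$ for an effective divisor $R$ on $C$. Formula \eqref{eq:v} becomes
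\begin{equation}\label{eq:vD}
v=v_b-\overline{\textstyle\int_b\varphi}\cdot D.
\end{equation}
In particular, $v_b$ is a holomorphic section of $\fg$, and $\db v=-\bar\varphi\otimes D$.

\emph{Step 2: $\cR_{n,x}$ has slope $\delta(x)\theta$ on the general fiber $Y_c$.} It suffices to prove this for an isotypic sheaf $\cG$ of type $x$. Up to an element of $\Pic^0(F)$, we have $\cG|_{Y_c}=p^*V$ for a bundle $V$ on $S_c$. Taking determinants gives $\deg V/\operatorname{rk}V=\delta(x)$. The bundle $\mathcal{E}nd(V)$ is the restriction of $p_*\mathcal{E}nd(\cG)$, so it is homogeneous by Lemma~\ref{lem:ss} for $S\to C$. Hence $V$ is semistable. After an isogeny it is an iterated extension of line bundles of equal degree \cite{Ati57}, as required.

\emph{Step 3: three auxiliary objects.} Lemma~\ref{lem:std}(i), applied to $E\subset F$, gives arbitrarily small invariant forms $t\,d\bar u\otimes\partial/\partial z$ which deform $F$ to an abelian surface. Necessarily $t\ne0$. So there is a constant $(0,1)$-form $\beta$ on $T/E$, restricting to $d\bar u$, such that $\beta\otimes\partial/\partial z$ is invariant. We pull $\beta$ back to $S$ and modify it equivariantly within its Dolbeault class, in a small neighborhood of $Z$, so that it vanishes near $Z$. Let $U\subset C$ be a small general disc away from $R$ and from this neighborhood.

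By Step~2 and Lemma~\ref{lem:conn}, for very general $c$ the algebra $\cR|_{Y_c}$ has a connection by derivations with curvature $-2\pi i\theta\otimes D$. Contracting it with a constant vector field transverse to $E$, we see that $d\bar u\otimes D$ is $\db$-exact in $\fg_v|_{Y_c}$. By generic base change, $\beta\otimes D$ is zero in $H^0(U,R^1q_*\fg_v)=H^1(q^{-1}(U),\fg_v)$. So there is a smooth section $w$ of $\fg_v$ over $U$ with
\[\db w=\beta\otimes D.\]
The symbol of $w$ is holomorphic, hence constant on each fiber. Locally over $S_c$ we have $w=w_0+\bar uD$ with $w_0$ holomorphic. The flow of $w_0$ consists of isomorphisms between the restrictions of $\cR$ to fibers of $p$, covering translations. They preserve the primary decomposition and the canonical connection. Therefore
\begin{equation}\label{eq:comm}
[w,D]=[w,v]=[v,D]=0.
\end{equation}

Finally, choose a smooth function $g_0$ on $C$ which equals $\overline{\int_c\varphi}$ near each point $c$ of $R$. The form $\db g_0-\bar\varphi$ vanishes near $R$ and so defines a class in $H^1(C,\cO_C(-R))$. Hence there is a smooth section $h$ of $\cO_C(-R)$ such that $\psi:=\db(g_0+h)-\bar\varphi$ has compact support in $U$. Put
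\[\tilde v=v+(g_0+h)D.\]
Near a point $b\notin Z$ over $R$ we have $\tilde v=v_b+hD$ by \eqref{eq:vD}, and this is holomorphic. So $\tilde v$ is a smooth section of $\fg$ over all of $S\setminus Z$, with $\db\tilde v=\psi\otimes D$.

\emph{Step 4: the deformation.} Consider the global form
\[\mu=\beta\otimes\tilde v+\psi\otimes w.\]
We have $\db\mu=(\psi\wedge\beta+\beta\wedge\psi)\otimes D=0$. Moreover $[\mu,\mu]=0$. Indeed, $\tilde v$ and $w$ commute by \eqref{eq:comm}, and their symbols preserve $\beta$ and $\psi$, because $\beta$ comes from $S$ and is constant over $U$, while $\psi$ comes from $C$.

The form $\beta\otimes v$ is invariant, and by \eqref{eq:vD} each element of $\Gamma$ multiplies $D$ by a constant. So the translates of $w$ also satisfy \eqref{eq:comm}, and the same computation shows that the $\Gamma$-average $\mu'$ of $\mu$ is admissible.

The deformation $Y_{t\mu'}$ is a torus fibration over $C$. Over an open subset of $C$, its fiber is the deformation of $F$ by $t\,d\bar u\otimes\partial/\partial z$, which is algebraic for a sequence $t\to0$. For these $t$, the quotient $Y_{t\mu'}/\Gamma$ is good by Propositions \ref{prop:ab} and \ref{prop:a2}, or is Moishezon. We conclude by Lemma~\ref{lem:adm}.
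\end{proof}

\section{Proofs of the main results}\label{sec:final}
\subsection{Existence of approximations}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
We must show that $Y$ is good. By Corollary~\ref{cor:surf}, Proposition~\ref{prop:a2} and \cite{CH24}, we may assume that $Y$ is a non-uniruled threefold with $a(Y)\le1$. By \cite[Proposition~1.11]{Lin17}, it is then bimeromorphic to one of the following:
\begin{enumerate}[(i)]
\item the quotient of the product of a surface and a curve by a diagonal action of $\Gamma$;
\item a compact Kähler manifold fibered over a curve in abelian surfaces;
\item the quotient by $\Gamma$ of an equivariant locally trivial fibration in non-algebraic two-dimensional tori over a curve;
\item $T/\Gamma$, where $T$ is a torus with $a(T)=0$.
\end{enumerate}
In case (i), $Y$ is projective over a surface. Case (ii) is Proposition~\ref{prop:ab}. In case (iii), the monodromy preserves a lattice, a complex structure and a Kähler class, so it is finite. After a Galois base change, Lemma~\ref{lem:std}(ii) reduces us to Propositions \ref{prop:a0} and \ref{prop:a1}.

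In case (iv), suppose first that $T$ is not simple. It has no elliptic quotient, so it contains an elliptic curve $E$. As $T$ has no divisors and $T/E$ has no curves, $T\to T/E$ satisfies $(*)$, and Proposition~\ref{prop:const} applies.

Now let $T$ be simple. After dividing by the translations in $\Gamma$, this group is cyclic of order $1$, $2$, $3$, $4$ or $6$ by Lemma~\ref{lem:arith}, and it has a fixed point. Since $Y$ is not exceptional, either the order is at most $2$ or $T$ has Picard number at most one. So Proposition~\ref{prop:torus} applies.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:four} and \ref{thm:prod}]
Let $X$ be the manifold in question. By Theorem~\ref{thm:main}, we may assume that the rational quotient, respectively the factor $Y$, is an exceptional threefold $T/\Gamma$. The fiber $\tilde X_y$ is connected and spans its projective space, so the connected group $G$ acts faithfully on it.

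For a uniruled fourfold we have $\tilde X_y=\PP_1$. So $G\subset\mathrm{PGL}_2$ and $\dim N\le1$. In Theorem~\ref{thm:prod}, we can choose $\tilde X$ with a bimeromorphic morphism to $M\times T$. Lemma~\ref{lem:fixed}, applied to a Hilbert scheme of $\PP_{r-1}\times M$, shows that the birational morphism $\tilde X_y\to M$ is $G$-invariant. So $G=1$ and $N=0$. In both cases we conclude by Proposition~\ref{prop:torus}.
\end{proof}

\subsection{Exceptional threefolds}
\begin{proof}[Proof of Theorem~\ref{thm:crit}]
By Theorem~\ref{thm:main}, we may assume that $Y=T/\Gamma$ is exceptional, with $\Gamma=\langle g\rangle$. As $Y$ contains no curves, the rational quotient map $h\colon X\to Y$ is holomorphic. Its general fiber is rationally connected, so $H^1(\cO_X)=0$ and $H^{2,0}(X)=h^*H^{2,0}(Y)$. Let $d=\dim X-3$. For a class $\alpha\in H^2(X,\R)$ with $h_*\alpha^d\ne0$ we put (compare \cite{CH24,HW26})
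\[\alpha^\natural=\alpha-\frac{h^*h_*(\alpha^{d+1})}{(d+1)\,h_*\alpha^d}.\]
This does not change if a class from $Y$ is added to $\alpha$. So it equals $(\alpha^{1,1})^\natural$ and has type $(1,1)$. Taking $\alpha$ rational and close to a Kähler class, we see that $h$ is projective.

We can take for $\tilde X$ a resolution of $X\times_YT$ which changes only finitely many fibers. Then $N=N(X)$ by Remark~\ref{rem:N}. If $\dim N(X)\le1$, Proposition~\ref{prop:torus} shows that $X$ is approximable.

Conversely, let $(X_t)$ be an algebraic approximation. The sheaf $R^1h_*\cO_X$ has finite support. It vanishes by the Leray spectral sequence, because $H^1(\cO_X)=0$ and $H^2(\cO_Y)\to H^2(\cO_X)$ is injective. By (R), $h$ deforms to maps $X_t\to Y_t$. The singularities of $Y$ are isolated quotient singularities of dimension three, hence rigid \cite{Sch71}. So the covering $T\to Y$ deforms as well, and $Y_t=T_t/\Gamma$ for a family of tori.

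If $X_t$ is projective, so is $T_t$. We can therefore restrict to a disc $\Delta\ni0$ on which the complex structure $J_t$ of $T_t$ is not constant. For very general $t\in\Delta$, all subtori and Hodge classes of $T_t$ persist over $\Delta$. So $T_t$ is simple and non-algebraic. Its Picard number is at most one. Otherwise, by Lemma~\ref{lem:arith}, every $J_s$ would commute with the sextic field $kK$. It would then lie in $kK\otimes\R$, which contains only finitely many square roots of $-1$.

Let $L$ be the line bundle on $X$ used to define $N(X)$. Passing to a power and twisting by a line bundle on $Y$ does not change $N(X)$, so we may assume $c_1(L)=c_1(L)^\natural$. As $h^{2,0}(X_t)=h^{2,0}(Y_t)$, this class remains of type $(1,1)$, and $L$ extends over $\Delta$. We pull back its direct image to the total space $\mathcal{T}$ of the family $(T_t)$ and divide by torsion. This gives a sheaf $\cF$ whose restriction to $T$ agrees, outside a finite set, with the sheaf defining $N(X)$.

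By Remark~\ref{rem:N}, for very general $t$ the sheaf $\cF_t$ has a non-zero map to a line bundle, after pull-back by multiplication by some integer. We can choose the integer and the class of the line bundle to be the same for uncountably many such $t$, and we perform this pull-back on $\mathcal{T}$. The pairs $(t,Q)$ in the corresponding component of the relative Picard space with $\Hom(\cF_t,Q)\ne0$ form an analytic set. It is proper over $\Delta$, so it maps onto $\Delta$. After shrinking $\Delta$ and a finite base change, $\cF$ thus has a non-zero map to a line bundle on $\mathcal{T}$.

Repeating the argument for the kernel, we obtain a filtration of $\cF$ with torsion-free quotients of rank one. They are flat over $\Delta$. So the filtration restricts to a filtration of $\cF_0$ whose quotients have rank one and first Chern classes in $\NS(T_t)$ for all $t$. Hence $\dim N(X)\le1$.

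To construct the examples, note that $\NS(T)_\Q$ is $\Gamma$-invariant by Lemma~\ref{lem:arith}. So there are linearized line bundles $L_1$, $L_2$ with independent first Chern classes. The space
\[\PP(\cO_T\oplus L_1\oplus L_2)/\Gamma\]
is singular only over a finite subset of $Y$. Let $X$ be a projective resolution of these singularities. It is a Kähler fivefold with rational quotient $Y$, and $N(X)$ is spanned by $c_1(L_1)$ and $c_1(L_2)$. The products $X\times\PP_m$ have the same rational quotient and the same space $N$.
\end{proof}

\begin{rem}\label{rem:exist}
We finally construct exceptional threefolds. Let $k$ be a cubic field with exactly one real embedding, $K=\Q(\sqrt{-1})$ or $\Q(\sqrt{-3})$, and $\mathbb{F}=k\otimes K$. Then $V=\mathbb{F}\otimes\R=(K\otimes\R)\oplus(K\otimes\C)$. Let $i\in K\otimes\R$ be a square root of $-1$, put $J=(-i,i)$, and set $T=(V,J)/\cO_{\mathbb{F}}$. A root of unity in $K$ provides $g$.

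Let $*$ be the involution of $\mathbb{F}$ over $k$. For $a^*=-a$, the form $\operatorname{Tr}_{\mathbb{F}/\Q}(axy^*)$ is alternating and $J$-invariant, so the Picard number of $T$ is at least three. If $T$ were algebraic, the theory of complex multiplication \cite{ST61} would give $J\in K'\otimes\R$ for a CM subfield $K'$ of $\mathbb{F}$. But $K$ is the only such subfield, and $J\notin K\otimes\R$. Since the field $\mathbb{F}$ acts on $T$, this torus is isogenous to a power of a simple torus. Being non-algebraic, it is simple. So $T/\langle g\rangle$ is exceptional.

Conversely, the complex structure of a torus defining an exceptional threefold is one of finitely many elements of $kK\otimes\R$. So there are only countably many such tori.
\end{rem}

\end{document}
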